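# The Spectrum of the Four Classical Diophantine Exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** A point of $\mathbb R^n$ has four classical exponents of Diophantine approximation: an ordinary and a uniform exponent for simultaneous approximation, and the same two for the dual linear form. Their *spectrum* is the set of all quadruples that occur. Laurent determined it for $n=2$. For $n\ge3$ the problem has remained open.

We determine the spectrum in every dimension. Besides the trivial bounds, it is described by $2n+2$ explicit inequalities. The proof treats the exponents as mean payoffs, and obtains the spectrum from coordinatewise minima of values of cycles. We also show that no such description exists once the intermediate exponents are included: their joint spectrum is not semialgebraic for any $n\ge3$.

## 1 Introduction

Diophantine exponents measure how well a point $\theta\in\mathbb R^n$ can be approximated by rational objects. The exponents $\lambda$ and $\hat\lambda$ concern rational points, and $\omega$ and $\hat\omega$ concern rational hyperplanes. The ordinary exponents $\lambda,\omega$ ask for good approximations at arbitrarily large scales, and the uniform exponents $\hat\lambda,\hat\omega$ ask for them at all large scales. Relations between these four numbers are called *transference inequalities*, and have been studied since Khintchine [6] and Jarník [5].

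To know all transference inequalities is to know the spectrum of $(\omega,\hat\omega,\hat\lambda,\lambda)$. Laurent [7] found it for $n=2$. Roy [13, Sect. 1] records the problem as open in higher dimension and reduces it to a combinatorial one. For $n\ge3$, several projections of the spectrum and parts of its boundary are known (see Table 1).

| Exponents | Dimension | Spectrum determined in |
|---|---|---|
| $\lambda,\omega$ | all $n$ | work of Khintchine and Jarník (see [14]) |
| $\hat\lambda,\hat\omega$ | all $n$ | [3, 8, 19] |
| $\hat\lambda,\lambda$ or $\hat\omega,\omega$ | all $n$ | [9] |
| triples with equality in the bounds of [1] | all $n$ | [16] |
| all four | $n=2$ | [7] |
| **all four** | **all $n$** | **Theorem 2** |

*Table 1. Spectra of the classical exponents.*

In this paper we solve the problem for every $n\ge2$. Apart from the trivial bounds, the spectrum is given by

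$$\hat\lambda\Big(1+\frac1\lambda\Big)\le1+\frac1\omega,\qquad \hat\omega(1+\lambda)\le1+\omega,$$

together with, for $k=1,\dots,n$,

$$\hat\lambda+\frac{\hat\lambda^2}{\lambda}+\dots+\frac{\hat\lambda^k}{\lambda^{k-1}}+\frac{n-k}{\hat\omega}\ \le\ 1\ \le\ \frac1{\hat\omega}+\frac{\omega}{\hat\omega^2}+\dots+\frac{\omega^{k-1}}{\hat\omega^k}+(n-k)\hat\lambda .$$

We also prove that the spectrum of all $2n$ exponents of Schmidt and Laurent is not semialgebraic when $n\ge3$.

Our approach comes from the work of Chatterjee, Doyen, Edelsbrunner, Henzinger and Rannou [2] on mean-payoff automata. They show that the vectors of lower mean payoffs of a strongly connected automaton are the coordinatewise minima of points in the convex hull of its cycle values. They recognize such a minimum by placing an orthant at the candidate vector and touching each facet separately. We follow this plan for the piecewise linear *systems* that govern Diophantine exponents. Systems are not finite-state, so the theorems of [2] do not apply as they stand, and we prove what we need.

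First, we define a family of cycles, and show that the coordinatewise minimum over any path-connected set of them lies in the spectrum. Second, we prove four groups of inequalities, one for each facet of the orthant. Third, we show that when these inequalities hold, two arcs of cycles stay inside the orthant and together reach all four facets. The longer proofs are in the appendix.

*Related works.* Systems come from the parametric geometry of numbers of Schmidt and Summerer [17] and Roy [13, 14]. The first two inequalities above are due to Schmidt and Summerer [17] (see also [4]). The case $k=1$ is due to German [3], and the case $k=n$ to Marnat and Moshchevitin [9]. Other proofs for $k=n$ appear in [10, 12], and our induction is in the spirit of Rivard-Cooke's proof by systems in [12]. We have not found the cases $1<k<n$ in the literature. Our main contribution is that the list is complete.

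Our cycles deform the regular graph of [18], and related constructions appear in [9, 14, 16]. Coordinatewise minima were studied in this setting by Roy [15], who showed that for $n=2$ all spectra are semialgebraic and closed under them. Rivard-Cooke and Roy [11] showed that both properties can fail for $n\ge3$, using specially designed exponents. They point out in [12] that these artificial examples were the only known non-semialgebraic spectra.

## 2 Exponents and Systems

**Exponents.** Fix $n\ge2$. Let $\theta\in\mathbb R^n$ be such that $u=(1,\theta)$ has $\mathbb Q$-linearly independent coordinates. For $0\le j<n$, the exponent $\omega_j$ (resp. $\hat\omega_j$) is the supremum of the $\eta$ for which

$$\|z\|\le Q,\qquad \|z\wedge u\|\le Q^{-\eta}$$

has a nonzero solution $z\in\bigwedge^{j+1}\mathbb Z^{n+1}$ for arbitrarily large $Q$ (resp. for all large $Q$). The classical exponents are $\lambda=\omega_0$, $\hat\lambda=\hat\omega_0$, $\omega=\omega_{n-1}$ and $\hat\omega=\hat\omega_{n-1}$. We use the coordinates

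$$A=1/\omega,\qquad B=1/\hat\omega,\qquad C=\hat\lambda,\qquad D=\lambda,$$

and write $\mathrm{Spec}_n$ for the set of all quadruples $(A,B,C,D)$ that occur.

**Systems.** A *system* is a continuous piecewise linear map $P=(P_0,\dots,P_n):[q_0,\infty)\to\mathbb R^{n+1}$, with finitely many pieces in each bounded interval, such that:

- (S1) $0\le P_0(q)\le\dots\le P_n(q)$ and $P_0(q)+\dots+P_n(q)=q$;
- (S2) on each piece, a block of consecutive components coincide and increase, and the other components are constant;
- (S3) the common value of the moving block, called the *level*, never jumps upward.

These are the generalized $(n+1)$-systems of [14, Sect. 4], with condition (G3) there restated as (S3). A system is *simple* if one component moves at a time, and *proper* if $P_0$ is unbounded. Put

$$R_j(q)=\frac{P_{n-j}(q)+\dots+P_n(q)}{P_0(q)+\dots+P_{n-j-1}(q)}\qquad(0\le j<n).$$

The following theorem is our only input from number theory.

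**Theorem 1 (Roy [13, 14, 15]).** *The set of tuples $(\hat\omega_j,\omega_j)_{0\le j<n}$ is closed in $[0,\infty]^{2n}$. It equals the set of tuples $(\liminf R_j,\limsup R_j)_{0\le j<n}$ of proper simple systems, and also that of all proper systems.*

For simple systems it is stated in this form in [12, Sect. 3.3]. The last clause holds because every system is within bounded distance of a simple one [14, Sect. 4].

**Exponents as mean payoffs.** By Theorem 1, $\mathrm{Spec}_n$ is closed, and it consists of the quadruples

$$A=\liminf\frac{P_0}{q-P_0},\quad B=\limsup\frac{P_0}{q-P_0},\quad C=\liminf\frac{P_n}{q-P_n},\quad D=\limsup\frac{P_n}{q-P_n}$$

of proper systems. Thus $A/(1+A)$ and $B/(1+B)$ are the lower and upper long-run averages of the slope of $P_0$. The same holds for $C$, $D$ and $P_n$.

For a nonempty set $T$ of quadruples, define

$$f_{\min}(T)=\big(\inf_T A,\ \sup_T B,\ \inf_T C,\ \sup_T D\big).$$

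In the coordinates $(A,-B,C,-D)$ this is the coordinatewise minimum of [2], extended to infinite sets.

**The inequalities.** Let $G_k(x)=1+x+\dots+x^{k-1}$. We consider the following conditions, where $1\le k\le n$:

$$0\le A\le B\le 1/n\le C\le D\le\infty,\qquad C\le1,\tag{0}$$

$$\frac{C}{1+A}\le\frac{D}{1+D},\tag{1}$$

$$\frac{A}{1+A}\le\frac{B}{1+D},\tag{2}$$

$$C\,G_k(C/D)+(n-k)B\le1,\tag{$3_k$}$$

$$B\,G_k(B/A)+(n-k)C\ge1.\tag{$4_k$}$$

If $D=\infty$, we read $C/D=B/(1+D)=0$ and $D/(1+D)=1$. If $A=0$, then $(4_1)$ reads $B+(n-1)C\ge1$, and $(4_k)$ is void for $k\ge2$.

## 3 The Vector Set of a Family of Cycles

Write $\langle x\rangle_a^b=\min(\max(x,a),b)$. A *cycle* is a triple $p=(\rho,a,b)$ of reals with $\rho\ge1$ and $0\le a\le b\le n-1$. We call $\rho$ its *ratio*.

A cycle describes the following motion. Start from the progression $1,\rho,\dots,\rho^n$, clamped between the floor $\rho^a$ and the ceiling $\rho^b$. Raise the ceiling by the factor $\rho$, then raise the floor by the factor $\rho$, and finally carry one component from the floor to the ceiling. The result is $\rho$ times the starting point.

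With

$$Z=\sum_{l=0}^{n-1}\rho^{\langle l\rangle_a^b},\qquad Y=\sum_{l=0}^{n}\rho^{\langle l\rangle_a^{b+1}},$$

we define the *value* $v(p)$ to be the quadruple

$$A(p)=\frac{\rho^a}{Y-\rho^a},\qquad B(p)=\frac{\rho^a}{Z},\qquad C(p)=\frac{\rho^b}{Z},\qquad D(p)=\frac{\rho^{b+1}}{Y-\rho^{b+1}}.$$

We call $p$ a *floor cycle* if $b=n-1$, and a *ceiling cycle* if $a=0$. The cycles that are of both kinds are the regular graphs of [18].

**Lemma 1.** *A floor cycle has $D(p)=\rho\,C(p)$, and its value satisfies (2) with equality. A ceiling cycle has $A(p)=B(p)/\rho$, and its value satisfies (1) with equality.*

*Proof.* For a floor cycle, $Y=Z+\rho^n$. Hence $D(p)=\rho^n/Z$, and both sides of (2) equal $\rho^a/Y$. For a ceiling cycle, $Y=1+\rho Z$. Hence $A(p)=1/(\rho Z)$, and both sides of (1) equal $\rho^{b+1}/Y$. ∎

So the values of floor and ceiling cycles lie on two hypersurfaces. Taking minima produces further points.

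**Example 1.** Let $n=3$. The floor cycle $(2,2,2)$ has value $(\frac14,\frac13,\frac13,\frac23)$, and the ceiling cycle $(2,0,0)$ has value $(\frac16,\frac13,\frac13,\frac25)$. Applying $f_{\min}$ gives $(\frac16,\frac13,\frac13,\frac23)$, where both (1) and (2) are strict.

In a strongly connected automaton, passing from one cycle to another takes bounded time and does not affect the averages. In a system, the passage does affect them. We therefore pass through a continuum of intermediate cycles and keep track of their values.

**Lemma 2 (Minimum Lemma).** *If $\Gamma$ is a nonempty path-connected set of cycles, then $f_{\min}(v(\Gamma))\in\mathrm{Spec}_n$.*

## 4 Computation of the Spectrum

**Theorem 2.** *For every $n\ge2$, the set $\mathrm{Spec}_n$ consists exactly of the quadruples that satisfy (0), (1), (2), and $(3_k)$, $(4_k)$ for $1\le k\le n$.*

We prove necessity in Section 4.1 and sufficiency in Section 4.2.

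### 4.1 Linear constraints on systems

Let $P$ be a proper simple system with quadruple $(A,B,C,D)$. Away from break points, the *index* $m(q)$ is the number of the moving component. Let $X_1\le\dots\le X_n$ be the resting components, and let $s$ be their sum. Thus

$$X_i=P_{i-1}\ \ (i\le m),\qquad X_i=P_i\ \ (i>m),\qquad s=q-P_m.$$

The uniform exponents can be read from the resting components alone.

**Lemma 3.** *We have $B=\limsup X_1/s$ and $C=\liminf X_n/s$. Moreover (0), (1) and (2) hold.*

Now choose $B'>B$, $0<C'<C$ and $D'>D$, with $D'=\infty$ if $D=\infty$. If $A>0$, also choose $0<A'<A$.

**Lemma 4 (Partial Sum Lemma).** *For $1\le k\le n$ and all large $q$,*

$$X_{n-k+1}+\dots+X_n\ge C'G_k(C'/D')\,s.$$

*If $A>0$ or $k=1$, then also*

$$X_1+\dots+X_k\le B'G_k(B'/A')\,s,$$

*where $G_1$ is the constant $1$.*

Since the $X_i$ are sorted,

$$(n-k)X_1+(X_{n-k+1}+\dots+X_n)\ \le\ s\ \le\ (X_1+\dots+X_k)+(n-k)X_n .$$

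Divide by $s$ and apply Lemmas 3 and 4. Letting $(A',B',C',D')$ tend to $(A,B,C,D)$ gives $(3_k)$ and $(4_k)$. This proves necessity.

### 4.2 Supporting the orthant

Fix a quadruple $y=(A,B,C,D)$ that satisfies all the inequalities. Call a cycle $p$ *admissible* if its value lies in the orthant at $y$, that is,

$$A(p)\ge A,\qquad B(p)\le B,\qquad C(p)\ge C,\qquad D(p)\le D.$$

By the Minimum Lemma, it suffices to find a path-connected set of admissible cycles on which each of these four bounds is attained or approached.

**Lemma 5 (Transfer Lemma).** *A floor cycle with $B(p)=B$ and $D(p)\le D$ has $A(p)\ge A$. A ceiling cycle with $C(p)=C$ and $A(p)\ge A$ has $D(p)\le D$.*

*Proof.* In the first case, Lemma 1 and (2) give

$$\frac{A(p)}{1+A(p)}=\frac{B}{1+D(p)}\ge\frac B{1+D}\ge\frac A{1+A}.$$

In the second case, Lemma 1 and (1) give

$$\frac{D(p)}{1+D(p)}=\frac{C}{1+A(p)}\le\frac C{1+A}\le\frac D{1+D}.\qquad∎$$

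**The main case.** Assume that $0<B<1/n$. Then $(3_1)$ and $(4_1)$ give

$$\frac1n<\frac{1-B}{n-1}\le C\le1-(n-1)B<1.\tag{5}$$

Define $\rho_B,\rho_C>1$ by $B\,G_n(\rho_B)=1$ and $C\,G_n(1/\rho_C)=1$.

**Lemma 6 (Curve Lemma).**

*(a) The floor and ceiling cycles with $B(p)=B$ form a continuous curve. It first runs through ceiling cycles, with $\rho$ decreasing from $\infty$ to $\rho_B$. It then runs through floor cycles, with $\rho$ increasing from $\rho_B$ to $\infty$. Along it, $C(p)$ is nondecreasing.*

*(b) The floor and ceiling cycles with $C(p)=C$ form a continuous curve. It first runs through floor cycles, with $\rho$ decreasing from $\infty$ to $\rho_C$. It then runs through ceiling cycles, with $\rho$ increasing from $\rho_C$ to $\infty$. Along it, $B(p)$ is nonincreasing.*

*(c) The two curves have a common point $p_0$, depending only on $B$ and $C$, whose ratio $\rho_0$ satisfies one of the following for some $2\le k\le n$:*

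- *$p_0$ is a floor cycle and $C\,G_k(1/\rho_0)+(n-k)B=1$;*
- *$p_0$ is a ceiling cycle and $B\,G_k(\rho_0)+(n-k)C=1$.*

**Lemma 7.** *The cycle $p_0$ is admissible.*

*Proof.* We have $B(p_0)=B$ and $C(p_0)=C$. As $k\ge2$, the function $G_k$ is strictly increasing on $[0,\infty)$.

In the floor case, comparison with $(3_k)$ gives $C/D\le1/\rho_0$, so $D(p_0)=\rho_0C\le D$. In the ceiling case, either $A=0$ or comparison with $(4_k)$ gives $B/A\ge\rho_0$, so $A(p_0)=B/\rho_0\ge A$. In both cases the Transfer Lemma supplies the remaining bound. ∎

The cycle $p_0$ touches the facets of $B$ and $C$. We reach the other two facets along the two curves.

**Lemma 8 (Support Lemma).** *There is a path-connected set $\Gamma$ of admissible cycles with $f_{\min}(v(\Gamma))=y$.*

*Proof.* Follow curve (a) forward from $p_0$. On its floor part, $D(p)=\rho\,C(p)$ tends to infinity. Stop at the first point where $D(p)=D$, or never if $D=\infty$, and call this arc $\Gamma_D$. On $\Gamma_D$ we have $B(p)=B$, $C(p)\ge C$ and $\sup D(p)=D$. While the arc is on the ceiling part, $\rho$ decreases, so $A(p)=B/\rho\ge A(p_0)\ge A$. On the floor part, $A(p)\ge A$ by the Transfer Lemma.

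Next follow curve (b) forward from $p_0$. On its ceiling part, $A(p)=B(p)/\rho$ tends to zero. Stop at the first point where $A(p)=A$, or never if $A=0$, and call this arc $\Gamma_A$. On $\Gamma_A$ we have $C(p)=C$, $B(p)\le B$ and $\inf A(p)=A$. While the arc is on the floor part, $\rho$ decreases, so $D(p)=\rho C\le D(p_0)\le D$. On the ceiling part, $D(p)\le D$ by the Transfer Lemma.

Take $\Gamma=\Gamma_A\cup\Gamma_D$. ∎

By the Minimum Lemma, $y\in\mathrm{Spec}_n$.

**The case $B=1/n$.** Here (0) and $(3_1)$ give $C=1/n$. Every cycle with $a=b$ has $B(p)=C(p)=1/n$. Let $\Gamma$ consist of:

- the floor cycles $(\rho,n-1,n-1)$ with $D(p)=\rho/n\le D$;
- the ceiling cycles $(\rho,0,0)$ with $A(p)=1/(n\rho)\ge A$;
- the cycles $(1,a,a)$, whose four values all equal $1/n$.

This set is path-connected. Its cycles are admissible by the Transfer Lemma and (0), and $f_{\min}(v(\Gamma))=y$. Hence $y\in\mathrm{Spec}_n$.

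**The case $B=0$.** Here $A=0$. For $0<t\le1$, put

$$y_t=\big(0,\ t/n,\ (1-t)C+t/n,\ D\big).$$

Conditions (0), (1) and (2) hold for $y_t$, since its third coordinate lies in $[1/n,C]$. The left side of $(4_1)$ is affine in $t$, and that of $(3_k)$ is convex in $t$. These inequalities hold at $t=0$ and at $t=1$, hence for all $t$. So $y_t\in\mathrm{Spec}_n$ by the previous cases, and $y\in\mathrm{Spec}_n$ because the spectrum is closed.

This completes the proof of Theorem 2.

## 5 Classical Transference Inequalities are Decidable

We identify $[0,\infty]$ with $[0,1]$ by $x\mapsto1/(1+x)$ when we speak of semialgebraic sets.

**Corollary 1.** *Let $n\ge2$.*

*(a) The set $\mathrm{Spec}_n$ is semialgebraic. It is decidable whether a given polynomial inequality with rational coefficients holds on it.*

*(b) The set $\mathrm{Spec}_n$ is closed under $f_{\min}$.*

*(c) If a pair $(\hat\lambda,\hat\omega)$ with $\hat\omega<\infty$ occurs, then among the points with these uniform exponents, one minimizes both $\lambda$ and $\omega$.*

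*Proof.* Part (a) follows from Theorem 2 and Tarski's decision procedure.

For (b), say that we *loosen* $A$ or $C$ by decreasing it, and $B$ or $D$ by increasing it. The inequalities (1), (2), $(3_k)$, $(4_k)$ remain true if we fix $A$, $D$, $B$, $C$ respectively and loosen the other three coordinates. The minimum of a finite set shares each coordinate with one of its points, so it satisfies all the inequalities. Infinite sets follow by closedness.

For (c), take a point with quadruple $v(p_0)$, which exists by the Minimum Lemma, and apply Lemma 7. If $\hat\omega=n$, use the cycle $(1,0,0)$ instead. ∎

*Comparison with [7].* For $n=2$, the inequalities $(3_1)$ and $(4_1)$ give Jarník's identity $\hat\lambda+1/\hat\omega=1$. Then (1) and (2) become Laurent's inequalities

$$\frac{\omega(\hat\omega-1)}{\omega+\hat\omega}\le\lambda\le\frac{\omega-\hat\omega+1}{\hat\omega}.$$

*Comparison with [3, 9, 17].* The inequalities of these papers do not suffice, already for $n=3$. The quadruple $(\omega,\hat\omega,\hat\lambda,\lambda)=(7,4,\frac12,\frac9{10})$ satisfies (0), (1), (2), and $(3_k)$, $(4_k)$ for $k=1,3$. It does not occur, since the left side of $(3_2)$ equals $37/36$.

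## 6 Intermediate Exponents

For $n=2$ the classical exponents are all the exponents $\hat\omega_j,\omega_j$. For $n\ge3$ one could hope to extend Theorem 2 to the whole family, whose spectrum is listed as an open problem in [12, 14]. No finite description by polynomial inequalities is possible.

**Theorem 3.** *For every $n\ge3$, the spectrum of $(\hat\omega_1,\omega_1,\hat\omega_2,\omega_2)$ is not semialgebraic. Hence neither is the spectrum of all $2n$ exponents.*

The reason is that these exponents can count. If $\hat\omega_1$ is about $g$ and $\omega_1$ is about $g^2$, then the top component of a system grows in steps of ratio about $g$. The exponent $\omega_2$ records how many such steps are made while $P_{n-3}$ rests.

## 7 Conclusion and Future Works

We have determined the joint spectrum of the four classical exponents in every dimension, and shown that the spectrum of the full family is not semialgebraic beyond dimension two. Theorem 3 uses four exponents, so it does not answer the question in [12] of whether a single pair $(\hat\omega_j,\omega_j)$ can have a non-semialgebraic spectrum. It would also be natural to look for the analogue of Theorem 2 for matrices.

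## A Proofs of Section 3

**Proof of Lemma 2.** Choose four cycles of $\Gamma$ that nearly attain the four extrema, and join them by a path in $\Gamma$. Since $\mathrm{Spec}_n$ is closed, it suffices to treat the case where $\Gamma$ is the image of a continuous map on $[0,1]$.

Run back and forth along this path with smaller and smaller steps. This gives cycles $p_i=(\rho_i,a_i,b_i)\in\Gamma$, for $i\ge0$, such that $\|p_{i+1}-p_i\|_\infty$ is less than $1$ and tends to $0$, and every point of $\Gamma$ is a limit point of $(p_i)$.

Define $V:[0,\infty)\to[1,\infty)$ by $V(0)=1$ and

$$V(i+x)=V(i)\Big(\rho_i\,\frac{i+2}{i+1}\Big)^x\qquad(0\le x\le1).$$

It is strictly increasing and unbounded. Put $f_i=V(i+a_i)$ and $F_i=V(i+b_i)$. Both sequences are strictly increasing, and

$$V(i)\le f_i\le F_i\le V(i+n-1).$$

Let $W_i(f,F)=\big(\langle V(i+l)\rangle_f^F\big)_{0\le l\le n}$.

*The system.* Round $i$ has three phases.

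1. Run through $W_i(f_i,x)$ as $x$ goes from $F_i$ to $F_{i+1}$. The moving entries are those with $V(i+l)>x$, and they include the last one.
2. Run through $W_i(x,F_{i+1})$ as $x$ goes from $f_i$ to $f_{i+1}$. The moving entries are those with $V(i+l)<x$, and they include the first one.
3. Keep the last $n$ entries of $W_i(f_{i+1},F_{i+1})$. Let the remaining entry $x$ go from $f_{i+1}$ to $F_{i+1}$, and list the entries in sorted order. This phase is empty if $f_{i+1}=F_{i+1}$.

The entries kept in phase 3 are the first $n$ entries of $W_{i+1}(f_{i+1},F_{i+1})$. The smallest of them is $f_{i+1}$ and the largest is $F_{i+1}$. So the round ends at $W_{i+1}(f_{i+1},F_{i+1})$, where the next round starts.

Parametrize the whole motion by the sum $q$ of the entries. In each phase the level is $x$. It jumps only between phases 1 and 2, from $F_{i+1}$ down to $f_i$. We therefore obtain a proper system $P$.

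*Its exponents.* The component $P_0$ is constant in phases 1 and 3. In phase 2 its slope is at least $1/(n+1)\ge P_0/q$, so $P_0/q$ is nondecreasing there. The component $P_n$ is constant in phases 2 and 3. In phase 1, if $r$ components move, its slope is $1/r\ge P_n/q$, so $P_n/q$ is nondecreasing there.

Hence the lower limit of $P_0/q$ and the upper limit of $P_n/q$ can be computed at the ends of phase 1. The upper limit of $P_0/q$ can be computed at the ends of phase 2, and the lower limit of $P_n/q$ at the ends of phase 3.

Let $Y_i$ be the sum of the entries of $W_i(f_i,F_{i+1})$, and $Z_i$ the sum of the first $n$ entries of $W_i(f_i,F_i)$. The quadruple of $P$ is then

$$\Big(\liminf\frac{f_i}{Y_i-f_i},\ \ \limsup\frac{f_i}{Z_i},\ \ \liminf\frac{F_i}{Z_i},\ \ \limsup\frac{F_{i+1}}{Y_i-F_{i+1}}\Big).$$

We have $V(i+x)/(V(i)\rho_i^x)\to1$ uniformly for $0\le x\le n$, and $b_{i+1}-b_i\to0$. So the four ratios differ from $A(p_i),B(p_i),C(p_i),D(p_i)$ by $o(1)$. Since $v$ is continuous, the quadruple of $P$ is $f_{\min}(v(\Gamma))$. ∎

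## B Proofs of Section 4

Let $P$ be a proper simple system. A *run* of $P_i$ is a maximal interval on which it moves. By properness, each component has infinitely many runs, and all runs are bounded. We write $t^-$ and $t^+$ for the two sides of a break point $t$.

If the index rises from $m$ to $m'$ at $t$, then (S3) gives $P_m(t)=\dots=P_{m'}(t)$, and $X$ does not change. If it drops from $m$ to $m'$, then $X_i$ changes from $P_{i-1}(t)$ to $P_i(t)$ for $m'<i\le m$, and the other entries do not change. This proves:

> **(R)** Each $X_i$, and hence $s$, is a nondecreasing step function. The entry $X_i$ can change only when the index drops from a value $\ge i$ to a value $<i$.

**Proof of Lemma 3.** We always have $P_0\le X_1$, $X_n\le P_n$ and $q-P_n\le s\le q-P_0$. Hence $B\le\limsup X_1/s$ and $C\ge\liminf X_n/s$.

Given $q$, let $t$ be the end of the last run of $P_0$ that starts before $q$. The index rises at $t$, so $P_0(t)=P_1(t)$. By (R),

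$$X_1(q)=X_1(t^-)=P_0(t),\qquad s(q)\ge s(t^-)=t-P_0(t).$$

Since $t\to\infty$ with $q$, we get $\limsup X_1/s\le B$.

Similarly, let $t$ be the start of the first run of $P_n$ that ends after $q$. Then $P_{n-1}(t)=P_n(t)$, and by (R),

$$X_n(q)=X_n(t^+)=P_n(t),\qquad s(q)\le s(t^+)=t-P_n(t).$$

Hence $\liminf X_n/s\ge C$. Now (0) follows from $X_1\le s/n\le X_n\le s$.

The ratio $P_0/q$ decreases while $P_0$ rests. So its lower limit $A/(1+A)$ is approached inside runs of $P_0$. In such a run,

$$\frac{P_n}{q}=\frac{X_n}{s}\Big(1-\frac{P_0}q\Big).$$

Thus $D/(1+D)=\limsup P_n/q\ge C/(1+A)$, which is (1).

Likewise, the upper limit $D/(1+D)$ of $P_n/q$ is approached inside runs of $P_n$. There $P_0/q=(X_1/s)(1-P_n/q)$, which gives (2). ∎

**Proof of Lemma 4.** Put $U_k=X_{n-k+1}+\dots+X_n$ and $c_k=C'G_k(C'/D')$. Then $c_1=C'$ and $c_k=C'(1+c_{k-1}/D')$. We show by induction that $U_k\ge c_ks$ for large $q$. The case $k=1$ follows from Lemma 3. Let $k\ge2$ and $j=n-k+1$.

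Suppose first that $m(q)<j$, so that $U_k(q)=P_j(q)+\dots+P_n(q)$. Let $t<q$ be the end of the last run of $P_n$. Then

$$U_{k-1}(t^-)=P_j(t)+\dots+P_{n-1}(t),\qquad s(t^-)=t-P_n(t)\ge P_n(t)/D'.$$

Also $P_n(t)=X_n(q)\ge C's(q)$. The induction hypothesis gives

$$U_k(q)\ \ge\ P_n(t)+U_{k-1}(t^-)\ \ge\ (1+c_{k-1}/D')P_n(t)\ \ge\ c_k\,s(q).$$

If $m(q)\ge j$, go back to the last piece on which the index was less than $j$. By (R), the sum $s-U_k=X_1+\dots+X_{j-1}$ has not changed since then, and $s$ has not decreased. So $U_k/s$ has not decreased, and the bound holds at $q$.

For the second claim, put $L_k=X_1+\dots+X_k$ and $b_k=B'G_k(B'/A')$. Then $b_1=B'$ and $b_k=B'(1+b_{k-1}/A')$. The case $k=1$ follows from Lemma 3. Let $k\ge2$ and $A>0$.

Suppose first that $m(q)\ge k$, so that $L_k(q)=P_0(q)+\dots+P_{k-1}(q)$. Let $t>q$ be the start of the next run of $P_0$. Then

$$L_{k-1}(t^+)=P_1(t)+\dots+P_{k-1}(t),\qquad s(t^+)=t-P_0(t)\le P_0(t)/A'.$$

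Also $P_0(t)=X_1(q)\le B's(q)$. Therefore

$$L_k(q)\ \le\ P_0(t)+L_{k-1}(t^+)\ \le\ (1+b_{k-1}/A')P_0(t)\ \le\ b_k\,s(q).$$

If $m(q)<k$, go forward to the next piece on which the index is at least $k$. By (R), $s-L_k$ does not change on the way, so $L_k/s$ does not decrease. The bound on that piece implies the bound at $q$. ∎

**Proof of Lemma 6.** Let $0<\beta<\gamma\le\beta\rho^{n-1}$. There is exactly one floor cycle and one ceiling cycle of ratio $\rho$ with $\rho^{b-a}=\gamma/\beta$. Both depend continuously on $(\rho,\beta,\gamma)$. For these two cycles, $\beta Z/\rho^a$ equals respectively

$$\Phi(\rho,\beta,\gamma)=\sum_{j=0}^{n-1}\max(\beta,\gamma\rho^{-j}),\qquad \Psi(\rho,\beta,\gamma)=\sum_{j=0}^{n-1}\min(\gamma,\beta\rho^{j}).$$

So the cycle has $B(p)=\beta$ and $C(p)=\gamma$ if and only if the corresponding sum equals $1$. Every floor or ceiling cycle with $B(p)<1/n$ or $C(p)>1/n$ arises in this way.

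In the range $\beta\le\gamma\le\beta\rho^{n-1}$, both sums are strictly increasing in $\beta$ and in $\gamma$, because one term equals $\beta$ and another equals $\gamma$. This range grows with $\rho$. The sum $\Phi$ is nonincreasing in $\rho$, and $\Psi$ is nondecreasing in $\rho$.

(a) Fix $\beta=B$. Both sums equal $nB<1$ at $\gamma=B$, and both equal $B\,G_n(\rho)$ at $\gamma=B\rho^{n-1}$. So each of $\Phi=1$ and $\Psi=1$ has a solution $\gamma$ in the range exactly when $\rho\ge\rho_B$. The solution is unique, and hence continuous in $\rho$. It is nondecreasing in $\rho$ for $\Phi$, and nonincreasing for $\Psi$. At $\rho=\rho_B$ both solutions give the cycle $(\rho_B,0,n-1)$. This proves (a).

(b) Fix $\gamma=C$. Both sums equal $C\,G_n(1/\rho)$ at $\beta=C\rho^{1-n}$, and both equal $nC>1$ at $\beta=C$. So each equation has a solution $\beta$ in the range exactly when $\rho\ge\rho_C$. It is unique and continuous in $\rho$, nondecreasing for $\Phi$ and nonincreasing for $\Psi$. At $\rho=\rho_C$ both solutions give the cycle $(\rho_C,0,n-1)$. This proves (b).

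(c) On curve (a), if $\rho\ge1/B$ then $\gamma\le1\le B\rho$. The equations then read $B+(n-1)\gamma=1$ on the ceiling part and $\gamma+(n-1)B=1$ on the floor part. By (5) and continuity, some point of the curve has $\gamma=C$. Let $\rho$ be its ratio, and put $\rho_0=\min(\rho,C/B)$.

Neither $\Phi(\cdot,B,C)$ nor $\Psi(\cdot,B,C)$ varies on $[C/B,\infty)$, and $C\le B\rho_0^{n-1}$. So there is a cycle $p_0$ of the same kind, with ratio $\rho_0$, such that $B(p_0)=B$ and $C(p_0)=C$.

Let $k$ be the number of $j\in\{0,\dots,n-1\}$ with $\rho_0^{\,j}\le C/B$. Then $k\ge2$, and the equation $\Phi=1$ or $\Psi=1$ takes the stated form. ∎

## C Proofs of Section 6

**Proof of Theorem 3.** For $g>1$, let $\Omega(g)$ be the set of finite values of $\omega_2$ at points with

$$\hat\omega_1\ge g/n,\qquad \omega_1\le2g^2,\qquad \hat\omega_2\ge g^2/n.\tag{6}$$

If the spectrum were semialgebraic, the sets $\Omega(g)$ would form a semialgebraic family. Their number of connected components would then be bounded independently of $g$. We show that it is unbounded.

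Below, the constants in $\ll$ and $\asymp$ depend only on $n$. We use the bounds

$$\frac1n\,\frac{P_n}{P_{n-2}}\le R_1\le2\,\frac{P_n}{P_{n-2}},\qquad \frac1n\,\frac{P_n}{P_{n-3}}\le R_2\le3\,\frac{P_n}{P_{n-3}}.\tag{7}$$

*Step 1: there is $K=K(n)\ge n$ such that, for $g>K$, the set $\Omega(g)$ lies in the union of the intervals $I_k=[(g/K)^k,(Kg)^k]$ with $k\ge2$.*

Take a proper simple system satisfying (6). Let $t_1<t_2<\cdots$ be the times at which the index rises from a value $\le n-2$ to a value $\ge n-1$. At $t_i$, the top four components have the form $(x_i,y_i,y_i,z_i)$.

Between $t_i$ and $t_{i+1}$, first only $P_{n-1}$ and $P_n$ move, and then only the other components move. At the change between these two stages, the top four components are $(x_i,y_i,y_{i+1},z_{i+1})$. So (6) and (7) give, for large $i$,

$$g\,y_i\ll z_i,\qquad z_{i+1}\ll g^2y_i,\qquad g^2x_i\ll z_i,\qquad \max_{[t_i,t_{i+1}]}R_2\asymp\frac{z_{i+1}}{x_i}.$$

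Suppose that $z_{i+1}>z_i$. When $P_n$ starts to move it equals $P_{n-1}$, so $y_{i+1}\ge z_i$. Hence

$$g z_i\le g y_{i+1}\ll z_{i+1}\ll g^2y_i\ll g z_i,$$

that is, $z_{i+1}/z_i\asymp g$.

Suppose that $x_{i+1}>x_i$. At some time in $(t_i,t_{i+1}]$, the index rises from a value $\le n-3$ to a value $\ge n-2$. At that time $P_{n-3}=P_{n-2}$, so $x_{i+1}\ge y_i$. Hence

$$z_{i+1}\ll g^2y_i\le g^2x_{i+1}\ll z_{i+1},$$

that is, $z_{i+1}/x_{i+1}\asymp g^2$.

For large $i$, let $h\le i$ be the last index with $x_h>x_{h-1}$. Then

$$\frac{z_{i+1}}{x_i}=\frac{z_h}{x_h}\prod_{l=h}^{i}\frac{z_{l+1}}{z_l}.$$

The first factor is $\asymp g^2$, and each other factor is $1$ or $\asymp g$. So, for a suitable $K$, the maximum of $R_2$ on $[t_i,t_{i+1}]$ lies in some $I_k$. For $g>K$ the union of the $I_k$ is closed in $\mathbb R$. It therefore contains $\omega_2$ whenever $\omega_2$ is finite.

*Step 2: for each $k\ge3$, the set $\Omega(g)$ meets $I_k$.*

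Start from the components $g^{1-n},\dots,g^{-1},1,g$. Before move $i=0,1,2,\dots$, the top three components are $g^{i-1},g^i,g^{i+1}$. Move $i$ raises one component continuously to $g^{i+2}$, with the list kept sorted. The component raised is the smallest one if $k-2$ divides $i$, and the one of value $g^{i-1}$ otherwise. This defines a proper simple system.

During move $i$, the component $P_n$ starts to grow only after $P_{n-2}$ has reached $g^i$ and $P_{n-3}$ has stopped. Also $P_{n-3}\le g^{i-1}$ throughout the move. Hence

$$g\le P_n/P_{n-2}\le g^2,\qquad P_n/P_{n-3}\ge g^2,$$

and (7) gives (6).

If $k-2$ divides $i$, then $P_{n-3}=g^{i-1}$ from the end of move $i$ to the start of move $i+k-2$, at which time $P_n=g^{i+k-1}$. During that later move, $P_n/P_{n-3}$ first falls to $g^2$ and then rises to $g^3$. So $\limsup P_n/P_{n-3}=g^k$. By (7), $\omega_2\in[g^k/n,\,3g^k]\subseteq I_k$.

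*Conclusion.* Fix $M\ge3$. For large $g$, each of $I_3,\dots,I_M$ is disjoint from all the other $I_k$. By Steps 1 and 2, $\Omega(g)$ then has at least $M-2$ connected components. So the spectrum of $(\hat\omega_1,\omega_1,\hat\omega_2,\omega_2)$ is not semialgebraic. It is a projection of the spectrum of all $2n$ exponents, which is therefore not semialgebraic either. ∎
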